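\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}{Example}[section]
\addtocounter{section}{-1}

\begin{document}

\title{Movable Singularities and the Painlev\'e Property in Arbitrary Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study algebraic differential equations of arbitrary order without natural boundary, meaning that the singular points of almost every solution form a set of length zero. We show that their movable singularities other than poles are governed by an algebraic quotient system, generated by regular functions on the phase space. Hence a regular system on a family of varieties without nonconstant functions has either the Painlev\'e property or a natural boundary. An equation of order at least two with no proper quotient has the Painlev\'e property if and only if it has no natural boundary and is not of general type. For Okamoto--Painlev\'e pairs we exclude natural boundaries, and obtain the geometric proof of the Painlev\'e property asked for by Saito, Takebe and Terajima.
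\end{abstract}
\maketitle

\section{Introduction}

The Painlev\'e property concerns global analytic continuation, and the classical tests give only necessary conditions for it. In order one there is an algebraic criterion, due to Fuchs, Poincar\'e and Painlev\'e: the equation must define a regular vector field on a family of complete curves (cf.\ \cite{P}, \cite{MP}). It rests on Painlev\'e's theorem that first order equations have no movable essential singularities. In higher order that theorem is false. Movable singularities can be essential, can accumulate, and can fill curves (cf.\ \cite{Ch}, \cite{FH}).

Okamoto \cite{O} showed that each Painlev\'e equation becomes regular on a family of open surfaces $S-Y$. Saito, Takebe and Terajima \cite{STT} recovered the equations from the pairs $(S,Y)$, using the fact that $S-Y$ has no nonconstant regular functions. They asked for a geometric proof of the Painlev\'e property of the resulting equations \cite[Remark 6.1]{STT}, and pointed to higher dimensions.

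The purpose of this paper is to prove, in every dimension, the implication
\[
\fbox{\begin{tabular}{c}Regular system on varieties\\ without nonconstant functions\end{tabular}}
\ \Longrightarrow\
\fbox{\begin{tabular}{c}Painlev\'e property,\\ or a natural boundary\end{tabular}}\,.
\]
No symplectic form, Lax pair or special compactification is assumed. The implication follows from a structure theorem for all systems without natural boundary (Theorem \ref{thm:main}). For equations with no proper quotient we deduce a necessary and sufficient condition for the Painlev\'e property (Theorem \ref{thm:iff}), and an extension of Painlev\'e's theorem to every order (Theorem \ref{thm:ess}).

Our main tool is the radius of meromorphy $R$ of the general solution. The function $-\log R$ and its translates by the flow are plurisubharmonic. When the singular set has length zero, their differentials span a complex subspace almost everywhere. Their level sets are then closed rectifiable currents with complex tangent planes and finite mass, hence algebraic cycles. These are the fibers of the quotient.

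The paper is organized as follows. In \S\ref{sec:def} we give definitions and state the results, and in \S\ref{sec:radius} we study $R$. In \S\ref{sec:level} we prove an algebraicity theorem for level sets of plurisubharmonic functions, which is applied in \S\ref{sec:quot} and \S\ref{sec:prim}. Okamoto--Painlev\'e pairs are treated in \S\ref{sec:OP}, and \S\ref{sec:ex} contains examples.

The Painlev\'e property of the six equations is of course known, by direct estimates (cf.\ \cite{Sh}) and by the Riemann--Hilbert correspondence (\cite{IIS}, \cite{IS}). General results are available for complete fibers \cite{Bu} and for autonomous equations on surfaces \cite{GR}. The use of plurisubharmonic variation along a foliation owes much to Brunella \cite{Br}. The proof of Proposition \ref{prop:conv} adapts ideas of Kobayashi--Ochiai \cite{KO} and McQuillan \cite{M}. Proposition \ref{prop:liou} belongs to Ueda theory (\cite{U}, \cite{Ko}; cf.\ also \cite{CFSTZ}), and we claim no novelty for its statement.

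One point remains open. The absence of natural boundary is an analytic condition. It cannot be removed from the implication above (Example \ref{ex:hilb}), and we do not know whether it can be removed from Theorem \ref{thm:iff}.

\section{Differential Systems and the Painlev\'e Property}\label{sec:def}

A \emph{system of order $n$} is a finitely generated field $K$ over $\C$ of transcendence degree $N=n+1$, with a derivation $v$ and an element $t$ such that $vt=1$. Every irreducible equation $P(t,y,\dots,y^{(n)})=0$ of order $n$ defines one. A \emph{regular model} is a smooth quasi-projective variety $X$ with function field $K$ on which $t$ and $v$ are regular. The map $t$ factors through a map $\pi:X\to B$ onto a smooth curve, with irreducible general fiber.

We fix a smooth projective compactification $\bar X$ whose boundary $D$ is a divisor, and write $\sigma$ for the canonical section of $\cO(D)$. A \emph{solution} is an integral curve of $v$ in $X$, regarded as a function of $t$. It is \emph{meromorphic} where it is holomorphic as a map to $\bar X$.

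\begin{Definition}
(1) The system has the \emph{Painlev\'e property} if there is a finite set $\Sigma\subset\C$ such that every solution continues meromorphically along every path in $\C-\Sigma$.

(2) A point $a\in\C$ is a \emph{singular point} of a solution if some continuation of it is meromorphic in a disc with $a$ on its boundary, and does not extend meromorphically to $a$.

(3) The system has \emph{no natural boundary} if, for almost every $x\in X$, the singular points of the solution through $x$ form a set of length zero.
\end{Definition}

Condition (3) allows countably many singular points of any nature, and also Cantor sets of length zero.

\begin{Theorem}\label{thm:main}
For a system without natural boundary there is a $v$-stable subfield $F=\C(Q)$ of $K$, containing $t$ and algebraically closed in $K$, with the following properties.
\begin{enumerate}
\item The radii of meromorphy of the general solution (\S\ref{sec:radius}) are constant along the general fiber of $X\dashrightarrow Q$.
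\item The system has the Painlev\'e property if and only if $\dim Q=1$.
\item For every regular model $X$, the field $F$ is generated by $F\cap\cO(X)$.
\end{enumerate}
\end{Theorem}

If $\dim Q>1$, then (3) gives a regular function on $X$ which is nonconstant on the general fiber of $\pi$. Hence we have:

\begin{Corollary}\label{cor:main}
Suppose that the general fiber of some regular model has no nonconstant regular functions. Then the system has either the Painlev\'e property or a natural boundary.
\end{Corollary}

For a prime divisor $E$ on a smooth model of $K$, let $p_E\ge0$ be the order of the pole of $v$ along $E$. We call $E$ \emph{horizontal} if $t$ is nonconstant on it.

\begin{Definition}\label{def:gt}
(1) The system is \emph{primitive} if there is no $v$-stable subfield containing $t$ whose transcendence degree lies strictly between $1$ and $N$.

(2) It is \emph{of general type} if there are an integer $k\geq0$ and nonzero rational $N$-forms $\eta_i$, whose ratios generate a field of transcendence degree $N$, such that $\ord_E\eta_i\ge-kp_E$ for all horizontal prime divisors $E$ on all smooth models.

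(3) Let $W\subset\C^n$ be a ball and $\Delta^*$ a punctured disc. A \emph{movable essential singularity} is a meromorphic map $\varphi:W\times\Delta^*\dashrightarrow\bar X$ of generic rank $N$ with the following properties. The curves $\varphi(c,\cdot)$ are tangent to $v$. We have $t\circ\varphi=a(c)+z^e$, with $a$ holomorphic and nonconstant and $e\ge1$. The map $\varphi$ extends meromorphically to no point of $W\times\{0\}$.
\end{Definition}

Condition (2) is purely algebraic. It is modelled on adjoint general type for foliations (cf.\ \cite{PS}).

\begin{Theorem}\label{thm:iff}
A primitive system of order $n\ge2$ has the Painlev\'e property if and only if it has no natural boundary and is not of general type.
\end{Theorem}

\begin{Theorem}\label{thm:ess}
A primitive system without natural boundary has no movable essential singularity.
\end{Theorem}

\section{Radius of Meromorphy}\label{sec:radius}

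We abbreviate plurisubharmonic to psh. A function $w$ on $X$ has \emph{logarithmic growth} if $w\le C-C\log\|\sigma\|$.

Let $\Phi(x,s)$ be the local flow of $v$. Let $R(x)$ be the supremum of the $r$ such that $\Phi$ extends meromorphically to $X'\times\{|s|<r\}$ for some neighborhood $X'$ of $x$. On $\Omega=\{(x,s):|s|<R(x)\}$ define $\rho(x,s)$ in the same way, using discs centered at $s$. Put
\[
U=-\log\rho,\qquad u=U(\cdot,0)=-\log R .
\]
These functions agree on the common part of any two regular models.

\begin{Lemma}\label{lem:R}
\begin{enumerate}
\item $U$ is psh or identically $-\infty$, and $u$ has logarithmic growth. Near a general point of a prime divisor $E=\{z=0\}$ on any smooth model, $R\ge c|z|^{2p_E}$ with $c>0$.
\item If $U\not\equiv-\infty$, then $(v-\partial_s)U=0$.
\item For every $x$, the function $\rho(x,\cdot)$ is the distance to a closed set $C_x\subset\C$. For almost every $x$, if $|s|<R(x)$ and $p\in C_x$ is nearest to $s$, then $t(x)+p$ is a singular point of the solution through $x$.
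\end{enumerate}
\end{Lemma}

{\it Proof.}
(1) By Levi's theorem, minus the logarithm of the radius of meromorphy of a meromorphic function is psh \cite[Ch.~1]{Si}. Apply this to $g\circ\Phi$ for generators $g$ of $K$, and take the maximum. The estimates follow from Cauchy's existence theorem.

(2) For small $a$ we have $\rho(\Phi(x,a),s)=\rho(x,s+a)$.

(3) Consider the discs with center $s$ and radius $\rho(x,s)$, for $|s|<R(x)$. If two of them meet, their intersection contains a point of the segment joining the centers. So the extensions of $\Phi$ agree there, and we can take for $C_x$ the complement of the union of the discs.

By Rothstein's theorem \cite[Theorem 4.1]{JP}, for fixed $s$ the radius of meromorphy of the single curve $\Phi(x,\cdot)$ at $s$ equals $\rho(x,s)$ for $x$ outside a pluripolar set. Both radii are $1$-Lipschitz in $s$, so for almost every $x$ they agree for all $s$. Move $s$ slightly towards $p$. The new closed disc lies in the old open one, except for the point $p$. If the solution extended to $p$, its radius at the new center would exceed $\rho$. \qed

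\begin{Lemma}\label{lem:PP}
If the system has the Painlev\'e property, then $R\ge\operatorname{dist}(t,\Sigma)$ on $X$. Conversely, if $u$ is constant on the general fiber of $\pi$, the system has the Painlev\'e property.
\end{Lemma}

{\it Proof.}
The inequality holds almost everywhere by Lemma \ref{lem:R} (3), hence everywhere since $u$ is psh.

For the converse, shrink $B$ so that $\pi$ is smooth with connected fibers and $B$ is finite \'etale over some $\C-\Sigma$. Then $u$ is the pull-back of an upper semicontinuous function on $B$, so $R$ is bounded below over any compact path in $B$. A meromorphic continuation of a solution lies in $X$ outside a discrete set of times. It can therefore be continued along the path in steps of fixed size. \qed

\medskip
In particular the Painlev\'e property does not depend on the regular model.

\section{From Plurisubharmonic Functions to Fibrations}\label{sec:level}

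In this section $X$ is any smooth irreducible quasi-projective variety of dimension $N$. Norms and volumes refer to the Fubini--Study form $\omega$ of a projective embedding of $\bar X$. Differentials of psh functions are weak differentials. Almost everywhere they are also approximate differentials.

\begin{Proposition}\label{prop:level}
Let $w_1,w_2,\dots$ be psh functions of logarithmic growth on $X$, and put $\mathcal K_x=\bigcap_j\ker dw_j(x)\subset T_xX$. Suppose that $\mathcal K_x$ is a complex subspace for almost every $x$. Then there is a dominant rational map $q:X\dashrightarrow Q$ with irreducible general fiber such that:
\begin{enumerate}
\item every $w_j$ is constant on the general fiber of $q$;
\item $\mathcal K_x=\ker dq(x)$ on a set of positive measure;
\item there is a psh function $\Theta\ge0$, constant on the general fiber, with $\Theta\le C(1+w_1^++\dots+w_l^+)$ for some $l$, such that the absolutely continuous part $(dd^c\Theta)_{ac}$ has rank $\dim Q$ on a set of positive measure.
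\end{enumerate}
\end{Proposition}

\begin{Lemma}\label{lem:minor}
Let $f_1,\dots,f_m$ be bounded psh functions on a ball, with standard regularizations $f_j^\epsilon$. Then $df_1^\epsilon\wedge\dots\wedge df_m^\epsilon$ converges in $L^1_{loc}$ to the pointwise product $df_1\wedge\dots\wedge df_m$.
\end{Lemma}

{\it Proof.}
Write $\partial f_I=\bigwedge_{j\in I}\partial f_j$. The product is a sum of terms $\pm\partial f_I\wedge\overline{\partial f_{I^c}}$, so it suffices to show that each $\partial f_I^\epsilon$ is Cauchy in $L^2_{loc}$. We may assume $0\le f_j\le1$.

The difference $\partial f_I^\epsilon-\partial f_I^{\epsilon'}$ is a sum of terms $\pm\partial h\wedge\partial a_2\wedge\dots\wedge\partial a_p$. Here $h=f^\epsilon-f^{\epsilon'}$ for one of the functions $f$, and the $a_j$ are regularizations of the others. Put $S=\bigwedge_j i\partial\bar\partial(a_j^2)\wedge\omega^{N-p}$, and let $\chi$ be a cut-off function. We have $2i\partial a_j\wedge\bar\partial a_j\le i\partial\bar\partial(a_j^2)$ and $2\,\partial h\wedge\bar\partial h=\partial\bar\partial(h^2)-2h\,\partial\bar\partial h$. So the square of the local $L^2$ norm of the term is at most
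\[
C\int\chi\, i\partial h\wedge\bar\partial h\wedge S\le C'\int_{\operatorname{supp}\chi}|h|\,\bigl(\omega+i\partial\bar\partial(f^\epsilon+f^{\epsilon'})\bigr)\wedge S .
\]
The measures on the right are bounded by a fixed multiple of the Bedford--Taylor capacity, and $h\to0$ in capacity \cite{BT}. \qed

\medskip
{\it Proof of Proposition \ref{prop:level}.}
Replacing the $w_j$ by all the functions $\max(w_j,-l)+l$, we may assume $w_j\ge0$. Let $\nu$ be the essential maximum of the complex codimension of $\mathcal K_x$. After renumbering, the form $\alpha=dw_1\wedge\dots\wedge dw_{2\nu}$ is nonzero on a set $A$ of positive measure. Put
\[
f=(w_1,\dots,w_{2\nu}),\qquad\cJ=|\alpha|,\qquad\Theta=\sum_{j\le2\nu}\log(1+e^{w_j}).
\]
On $\{|f|\le M\}$ we have $i\partial w_j\wedge\bar\partial w_j\le C_M(dd^c\Theta)_{ac}$ for $j\le2\nu$. So $(dd^c\Theta)_{ac}$ has rank at least $\nu$ on $A$. It remains to construct $q$ with $\dim Q=\nu$ satisfying (1) and (2). We may assume $0<\nu<N$.

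\smallskip
\emph{Step 1: the level sets are algebraic.}
By logarithmic growth, $dd^c\Theta$ extends to a closed positive current $T$ on $\bar X$. All the integrals $\int T_{ac}^p\wedge\omega^{N-p}$ are finite \cite[\S2]{Bo}. Hence each $\partial f_I$ is square integrable on $\{|f|\le M\}$, and $\cJ$ is integrable there.

After removing a null set, $\ker df=\mathcal K_x$ is complex at every point of $A$. Moreover $A$ is a countable union of Borel pieces, on each of which $f$ and $df$ agree with a $C^1$ submersion and its differential \cite[3.1.16]{F}. So $M_y=A\cap f^{-1}(y)$ is countably rectifiable, with complex tangent planes, and is oriented by $\alpha$. For $g\in C_c^\infty(\R^{2\nu})$ the coarea formula gives
\[
\int g(y)\,[M_y]\,dy=g(f)\,\alpha ,
\]
and shows that $[M_y]$ has finite mass for almost every $y$.

By Lemma \ref{lem:minor} we have $d(g(f)\alpha)=0$ and $d(g(f)w_j\alpha)=g(f)\,dw_j\wedge\alpha=0$. Testing against countably many forms, we see that $[M_y]$ and all the $w_j[M_y]$ are closed for almost every $y$.

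A closed locally rectifiable current with integer multiplicities and of bidimension $(d,d)$ is a holomorphic chain, by Alexander's theorem \cite{A}. By finiteness of mass and Bishop's theorem \cite{Bi}, our chain is algebraic. Thus, for almost every $y$, the set $M_y$ coincides up to a null set with an algebraic set $Z_y\subset\bar X$ of pure codimension $\nu$. Since $w_j[M_y]$ is closed, $w_j$ is almost everywhere constant on each component of $Z_y$.

\smallskip
\emph{Step 2: for $y$ in a set $Y_0$ of positive measure, $\cJ^\kappa$ is integrable on $Z_y$ for some $\kappa=\kappa(y)>0$.}
Choose $Y_0$ so that the $Z_y$ are nonempty, have degree at most $\delta$, and impose the same number $r$ of conditions on forms of degree $\delta$. The $r$-tuples of points of $M_y$ which impose independent conditions form a set of positive measure.

Apply Fubini's theorem in $C^1$ coordinates which straighten $f$ on the pieces of $A$. After shrinking $Y_0$, we find $C^1$ maps $x_1(y),\dots,x_r(y)$ which give such a tuple for each $y\in Y_0$. By Cramer's rule, shrinking again, the forms of degree $\delta$ vanishing on $Z_y$ have a basis $P_\beta(y,\cdot)$ whose coefficients are $C^1$ functions of $y$. Differentiating the identity $P_\beta(f(x),x)=0$ at density points of $A\cap f^{-1}(Y_0)$ gives
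\[
d_xP_\beta=-\sum_j\frac{\partial P_\beta}{\partial y_j}\,dw_j .
\]

Let $Z$ be a component of $Z_y$. Choose $\nu$ of the $P_\beta$ with independent differentials at a general point of $Z$, and take the wedge product of these equations and their conjugates. We obtain
\[
\cJ\,\|\Gamma\|=c\,\|d_xP_1\wedge\dots\wedge d_xP_\nu\|^2,\qquad\Gamma=\det(\partial_yP,\partial_y\bar P),
\]
almost everywhere on $Z$, for almost every $y\in Y_0$. The right side is bounded and generically nonzero. So $\Gamma$, which is a polynomial in $x$ and $\bar x$, is not identically zero on $Z$. A small negative power of $\|\Gamma\|$ is therefore integrable on $Z$, and the claim follows.

\smallskip
\emph{Step 3: an algebraic family.}
Choose $\epsilon_j>0$ so small that $\Psi=\sum\epsilon_jw_j$ is psh of logarithmic growth. By the Ohsawa--Takegoshi theorem \cite{De} there is an ample line bundle $G$ on $\bar X$ with the following property. For each $k\geq1$ there are finitely many rational sections $\gamma_{kl}$ of $G$, regular on $X$, such that
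\[
\int_X\|\gamma_{kl}\|^2e^{-k\Psi}<\infty,\qquad\sum_l\|\gamma_{kl}\|^2\ge e^{k\Psi}.
\]
Call an irreducible subvariety $Z$ \emph{$m$-small} if every $\|\sigma\|^m\|\gamma_{kl}\|$ is bounded on $Z\cap X$. In that case $k\Psi\le C_k-2m\log\|\sigma\|$ on $Z\cap X$ for all $k$. So $\Psi$ is bounded above on $Z\cap X$. Then so are all the $w_j$, which are therefore constant there.

Let $Z$ be a component of $Z_y$, for almost any $y\in Y_0$. Since $\Psi$ is almost everywhere constant on $Z$, the coarea formula gives $\int_Z\|\gamma_{kl}\|^2\cJ^{-1}<\infty$. By Step 2 and H\"older's inequality, $\gamma_{kl}\in L^p(Z)$ with $p>0$ independent of $k$ and $l$. This bounds the orders of the poles of all the $\gamma_{kl}$ on a resolution of $Z$. Hence $Z$ is $m$-small for some $m$.

These $Z$ cover a set of positive measure. So for some $m$ there is an irreducible closed subset $\mathcal T$ of the Chow variety whose members cover $\bar X$, and in which the $m$-small members are Zariski dense. For each $k,l$, boundedness of $\|\sigma\|^m\|\gamma_{kl}\|$ is a constructible condition on the member. Hence the very general member $Z_\tau$ is $m$-small, and all the $w_j$ are constant on it.

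\smallskip
\emph{Step 4: the fibration.}
For almost every pair $(\tau,x)$ with $x\in Z_\tau$ we now have $T_xZ_\tau\subset\mathcal K_x$. Equality holds when $x\in A$, by dimension. Since $A$ has positive measure, the rational map $(\tau,x)\mapsto T_xZ_\tau$ depends only on $x$. So the $Z_\tau$ are leaves of a rational distribution, and exactly one of them passes through a general point. This defines $q:X\dashrightarrow Q=\mathcal T$, and (2) holds on $A$. Where $q$ is a submersion, the derivatives of $w_j$ along the fibers vanish, which gives (1). \qed

\section{From Movable Singularities to Quotient Systems}\label{sec:quot}

Consider a system without natural boundary. If $R\equiv\infty$, Theorem \ref{thm:main} holds with $F=\C(B)$, so assume $R\not\equiv\infty$. For almost every $x$ put
\[
\mathcal K_x=\{\zeta\in T_xX:\ dt(\zeta)=0,\ d_xU(x,s)(\zeta)=0\text{ for almost all }s\}.
\]
The hypothesis on natural boundaries enters only through the next lemma.

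\begin{Lemma}\label{lem:complex}
For almost every $x$, the space $\mathcal K_x$ is a complex subspace.
\end{Lemma}

{\it Proof.}
We first show that for almost every $x$ the measure $\mu_x=U_{s\bar s}(x,\cdot)$ is singular with respect to Lebesgue measure. By Lemma \ref{lem:R} (3), the function
\[
\psi(s)=\tfrac12\bigl(|s|^2-\rho(x,s)^2\bigr)=\sup_{p\in C_x}\bigl(\re\bar ps-\tfrac12|p|^2\bigr)
\]
is convex. Its gradient is almost everywhere the nearest point $p(s)\in C_x$, and these points lie in a set of length zero. So on almost every horizontal line the monotone function $\re p(s)$ takes its values, almost everywhere, in a null set. Its derivative therefore vanishes almost everywhere. The same holds for $\operatorname{Im}p(s)$ on vertical lines. Hence the Laplacian $\Delta\psi$ is singular. Since $|\nabla\rho|=1$, we have $\Delta U=\rho^{-2}\Delta\psi$, and the claim follows.

Let $z_j$ be local coordinates on $X$. Since $U$ is psh, the measure $U_{z_j\bar s}$ is absolutely continuous with respect to $U_{s\bar s}=\int\mu_x\,dx$. Therefore, for almost every $x$:
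\begin{enumerate}
\item[(a)] $U_{z_j}(x,\cdot)$ is locally integrable, and its $\bar\partial$-derivative is a singular measure;
\item[(b)] for almost every $s$, the function $U(\cdot,s)$ has approximate differential $d_xU(x,s)$ at $x$.
\end{enumerate}
Fix such an $x$ and a vector $\zeta\in\mathcal K_x$. Since $\re\sum\zeta_jU_{z_j}=0$, the real function $b(s)=d_xU(x,s)(i\zeta)$ equals $2i\sum\zeta_jU_{z_j}$. We must show that $b=0$.

By (a), $b$ has locally bounded variation and a singular derivative. By the Calder\'on--Zygmund theorem \cite[Theorem 3.83]{AFP}, almost every $s_0$ satisfies
\begin{equation}\label{eq:CZ}
\int_{|s-s_0|<r}|b(s)-b(s_0)|=o(r^3).
\end{equation}
For small $r>0$ and $s$ near $s_0$, put $\theta(s)=(1-r)s+rp(s)$. Since $p$ is the gradient of a convex function, $|\theta(s)-\theta(s')|\ge(1-r)|s-s'|$. So $\theta$ pushes Lebesgue measure to a measure with bounded density.

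We have $\rho(x,\theta(s))=(1-r)\rho(x,s)$. By the Lipschitz property, the function $x'\mapsto\rho(x',s)-\rho(x',\theta(s))$ thus attains its maximum $|s-\theta(s)|$ at $x$. By (b), its approximate differential at $x$ vanishes for almost every $s$. This means $b(s)=(1-r)\,b(\theta(s))$, and so
\[
r|b(s_0)|\le|b(s)-b(s_0)|+|b(\theta(s))-b(s_0)|.
\]
Integrate over $|s-s_0|<r$. As $|\theta(s)-s_0|\le Cr$, the right side gives $o(r^3)$ by \eqref{eq:CZ}. Hence $b(s_0)=0$. \qed

\medskip
{\it Proof of Theorem \ref{thm:main}.}
Take $s\in\Q[i]$, a rational number $r>|s|$ and an integer $j\ge1$. Put $\ell=j(u+\log r)-\log(r-|s|)$, and
\[
w=\max\{U(\cdot,s),\ell\}\ \text{ on }\{R>r\},\qquad w=\ell\ \text{ elsewhere}.
\]
On $\{R>r\}$ we have $U(\cdot,s)\le-\log(r-|s|)$, while $\ell\ge-\log(r-|s|)$ on the complement. So $w$ is psh on $X$, and $w\le C(1+u^+)$. At a point of $\{r<R<\infty\}$ we have $w=U(\cdot,s)$ for large $j$.

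Consider the countable family consisting of these $w$, together with $u$, $\log|t|$ and $\log|t-1|$. Convergence of psh functions implies convergence of their differentials in $L^1_{loc}$, so $d_xU(\cdot,s)$ depends continuously on $s$ in $L^1_{loc}$. It follows that the common kernel of the differentials of our family is $\mathcal K_x$ almost everywhere. By Lemma \ref{lem:complex}, Proposition \ref{prop:level} applies. We obtain $q:X\dashrightarrow Q$ and a function $\Theta$ with
\begin{equation}\label{eq:Theta}
\Theta\le C(1+u^++\log^+|t|).
\end{equation}
Put $F=\C(Q)$. It contains $t$ and is algebraically closed in $K$, and assertion (1) holds.

By Proposition \ref{prop:level} (1) and (2), a rational vector field $\xi$ is tangent to the fibers of $q$ if and only if $\xi t=0$ and $\xi U=0$. So $F$ does not depend on the model. By Lemma \ref{lem:R} (2), if $\xi$ satisfies these equations then so does $[v,\xi]=[v-\partial_s,\xi]$. For $g\in F$ we get $\xi(vg)=v(\xi g)-[v,\xi]g=0$. Hence $F$ is $v$-stable.

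If $\dim Q=1$, the Painlev\'e property follows from Lemma \ref{lem:PP}. Conversely, if the property holds, then at almost every point $\rho(x,s)=|t(x)+s-a|$ for some $a\in\Sigma$. Hence $\mathcal K_x=\ker dt$ almost everywhere, and $\dim Q=1$. This proves (2).

For (3), use flattening to choose a smooth projective model $\bar Q$ such that no prime divisor of $X$ is mapped into a subset of codimension two. Let $D_Q$ be the sum of the finitely many prime divisors of $\bar Q$ which are not the image of a divisor of $X$.

We have $\Theta=q^*\Theta_Q$, with $\Theta_Q$ psh on a Zariski open subset of $\bar Q$. If a divisor of $\bar Q$ is the image of a divisor $E\subset X$, then $q$ is open at a general point of $E$. So $\Theta_Q$ is bounded above near a general point of that divisor. Hence $\Theta_Q$ extends to $\bar Q-D_Q$. The same argument, applied to divisors on a blow-up of $\bar X$, shows that it has logarithmic growth along $D_Q$.

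Thus a multiple of $D_Q$ is cohomologous to a closed positive current $T$ with $\int T_{ac}^{\dim Q}>0$. By Boucksom's theorem \cite[Theorem 1.2]{Bo}, $D_Q$ is big. So $\cO(\bar Q-D_Q)$ generates $F$. The pull-backs of these functions have no polar divisor in $X$, and are therefore regular. \qed

\section{Primitive Systems}\label{sec:prim}

\begin{Lemma}\label{lem:forms}
Suppose that a primitive system has neither a natural boundary nor the Painlev\'e property. Then there are an integer $k$ and rational $N$-forms $\eta_i$, whose ratios generate a field of transcendence degree $N$, such that
\[
\int_{|t|<M}|\eta_i|^2\min(1,R)^k<\infty\qquad\text{for every }M .
\]
In particular the system is of general type.
\end{Lemma}

{\it Proof.}
By primitivity and Theorem \ref{thm:main} we have $F=K$. So $\Theta$ defines a positively curved singular metric, with positive non-pluripolar mass, on a multiple $L$ of $D$. By the theorem of Darvas and Xia \cite[Theorem 1.1]{DX}, the sections $\eta$ of $K_{\bar X}+mL$ with $\int|\eta|^2e^{-m\Theta}<\infty$ form a space of dimension at least $cm^N$ for large $m$.

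If the map defined by this space were not generically finite, restriction to a general hyperplane section would be injective on it. Its dimension would then be $O(m^{N-1})$. So the map is generically finite for large $m$, and \eqref{eq:Theta} gives the integral estimate. By Lemma \ref{lem:R} (1), the estimate implies $\ord_E\eta_i\ge-kp_E$ for every horizontal $E$. \qed

\medskip
{\it Proof of Theorem \ref{thm:ess}.}
Let $\varphi$ be as in Definition \ref{def:gt} (3). Suppose first that the system has the Painlev\'e property. Take $c$ general and $z_1$ small and general. By Lemma \ref{lem:PP}, the formula $\varphi(c,z)=\Phi(\varphi(c,z_1),z^e-z_1^e)$ extends $\varphi$ across $z=0$.

Otherwise take the forms of Lemma \ref{lem:forms}. Choose a general time $t_1$ close to $a(c_0)$, for a general $c_0$. Shrink $W$ around $c_0$ so that each of the $e$ branches of $c\mapsto\varphi(c,(t_1-a(c))^{1/e})$ is holomorphic and injective. Two solutions which meet in $X$ agree after continuation to $t_1$. So for small $z$ the map $\varphi$ is at most $e^3$-to-one on a dense open set of full measure.

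Moreover $R(\varphi(c,z))\ge|z|^e$ wherever $\varphi$ is a local isomorphism to $X$. Hence $\int|\varphi^*\eta_i|^2|z|^{ek}<\infty$, and the $\varphi^*\eta_i$ are meromorphic across $z=0$. Every $g\in K$ is algebraic over the ratios of the $\eta_i$, so $g\circ\varphi$ is meromorphic across $z=0$ too. In both cases we have a contradiction. \qed

\begin{Proposition}\label{prop:conv}
If a system of general type has the Painlev\'e property, then its general solution is algebraic.
\end{Proposition}

{\it Proof.}
Let $k$ and $\eta_i$ be as in Definition \ref{def:gt} (2). Shrink $X$ so that it is affine and smooth over $B$, its canonical bundle is trivial, and the $\eta_i$ are regular. Let $(S_0,D_0)$ be a simple normal crossing compactification on which $t$ is a morphism. Choose $h_j\in\cO(X)$ such that $H=1+\sum|h_j|$ satisfies $\|\sigma_{D_0}\|^{-1}\le CH$.

\smallskip
\emph{Step 1.} We claim that for each $\epsilon>0$ there are an integer $l$ and finitely many $g_j\in K^*$ such that, with $\Lambda=1+\sum|vg_j/g_j|$,
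\begin{equation}\label{eq:int}
\int|\eta_i|^2\Lambda^{-2l}H^{-2\epsilon}<\infty
\end{equation}
over every compact subset of the $t$-line which avoids a certain finite set.

We ignore non-horizontal divisors and omit pull-backs from the notation. Define compactifications $(S_j,D_j)$ of $X$ inductively. Let $S_{j+1}\to S_j$ be a log resolution on which the norm $\|v\|_j$ of $v$ in $T_{S_j}(-\log D_j)$ is comparable to $\|\sigma_{P_j}\|^{-1}$, for a divisor $P_j$ supported on $D_{j+1}$. We have $P_j\geq0$ because $vt=1$.

Put $Z_j=\operatorname{div}_{S_j}\eta_i+D_j$ and $A_j=Z_{j+1}-Z_j\ge0$. Then $A_j$ is the divisor of the determinant of $T_{S_{j+1}}(-\log D_{j+1})\to T_{S_j}(-\log D_j)$. By Cramer's rule the poles of $v$ on $S_{j+1}$ are at most $P_j+A_j$. Hence $Z_l\ge Z_{j+1}\ge-k(P_j+A_j)$ for $j<l$. Summing over $j$, we obtain
\[
(l+k)Z_l\ge-k\sum_{j<l}P_j+kZ_0 .
\]
So for large $l$ the divisor $Z_l+\sum P_j+\epsilon D_0$ has a positive coefficient along each component of $D_l$. This makes $\eta_i\,\|\sigma_{D_0}\|^{\epsilon}\prod\|v\|_j^{-1}$ square integrable. Finally, choose the $g_j$ so that the $d\log g_j$ generate the logarithmic cotangent bundles of $S_0,\dots,S_{l-1}$ locally. Then $\|v\|_j\le C\Lambda$, and \eqref{eq:int} follows.

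\smallskip
\emph{Step 2.} Let $X_0$ be a very general fiber of $\pi$, with a volume form $\omega_0$, and let $\Delta$ be a small closed disc in the $s$-line. By Lemma \ref{lem:PP}, $\Phi$ is meromorphic on $X_0\times\Delta$. It is injective where it is holomorphic with values in $X$. Write $\Phi^*\eta_i=G_i\,\omega_0\wedge ds$. We claim that $G=(G_i)$ is holomorphic after shrinking $\Delta$.

Let $\Gamma$ be a polar component of $G_i$. Blow up the Zariski closure of $\Phi(\Gamma)$ repeatedly. The order of the Jacobian along $\Gamma$ drops at each step, so eventually this closure is a divisor $E$. The local ring of $E$ consists of the $g\in K$ for which $g\circ\Phi$ has no pole along $\Gamma$. It is therefore $v$-stable, and $p_E=0$. If $E$ were horizontal, $\eta_i$ would have no pole along $E$, and $G_i$ would have none along $\Gamma$. So $\Gamma=X_0\times\{s\}$ with $s\ne0$, and the claim follows.

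\smallskip
\emph{Step 3.} Rescale $\Delta$ to the unit disc. For $x\in X_0$ let $\tau(r)$ be the mean of $\log^+\|G(x,s)\|$ over $|s|=r$. Below, $\lambda(x)$ denotes $1+\sum|\log|b_j(x)||$ for suitable nonzero rational functions $b_j$ on $X_0$. Constants do not depend on $x$.

Every $g\in K^*$ satisfies an equation $\sum a_j(\eta)g^{e-j}=0$, where the $a_j$ are homogeneous polynomials of equal degree and $a_0(\eta)\ne0$. Then $a_0(G)\cdot g\circ\Phi$ is holomorphic and bounded by a power of $\|G\|$. By Jensen's formula, the Nevanlinna characteristic of $g\circ\Phi(x,\cdot)$ is at most $C_g(\tau(r)+\lambda)$, where $C_g$ depends only on the equation. So the mean of $\log H$ over $|s|=r$ is at most $C_0(\tau(r)+\lambda)$. We take $\epsilon=1/(4C_0)$ in Step 1, before choosing $X_0$ and $\Delta$.

For $\frac12\le r<r'\le1$, the lemma on the logarithmic derivative \cite[Lemma 2.3]{H} bounds the mean of $\log\Lambda$ over $|s|=r$ by $C\log(2+\tau(r')+\lambda)-C\log(r'-r)$. Put
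\[
I(x)=\int_\Delta\|G\|^2\,(\Lambda^{-2l}H^{-2\epsilon})\circ\Phi .
\]
By \eqref{eq:int} and the injectivity of $\Phi$, we have $\int_{X_0}I\,|\omega_0|^2<\infty$. Now average the inequality
\[
\log^+\|G\|\le\tfrac12\log^+\bigl(\|G\|^2\Lambda^{-2l}H^{-2\epsilon}\bigr)+l\log\Lambda+\epsilon\log H
\]
over the annulus $r<|s|<(r+r')/2$. Using the concavity of the logarithm, we get
\[
\tau(r)\le\tfrac12\tau(r')+C\bigl(\log^+I+\lambda-\log(r'-r)\bigr).
\]
Iteration along $r_j=1-2^{-j-1}$ gives $\tau(1/2)\le C(\log^+I+\lambda)$. By subharmonicity and Cauchy's estimates,
\[
|\partial_s^jG_i(x,0)|\le C_j\bigl((1+I(x))e^{\lambda(x)}\bigr)^C
\]
with $C$ independent of $j$.

The function $\partial_s^jG_i(\cdot,0)$ is the coefficient of the Lie derivative $L_v^j\eta_i$ along $X_0$. It is regular on $X_0$, and by the last estimate its poles at infinity have order bounded independently of $j$. Since $X_0$ is very general, the forms $L_v^j\eta_i$ span a finite dimensional vector space over $\C(B)$.

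\smallskip
\emph{Step 4.} After shrinking $B$, a basis of this space defines a generically finite map from $X$ to $\mathbf P^m\times B$, under which $v$ corresponds to a regular Riccati vector field. By \cite{Se}, $v$ is regular on the normalization of the closure of the image. Let $S'$ be the normalization of that variety in $K$. Each horizontal branch divisor is $v$-invariant, since otherwise there would be movable branch points. Shrinking $B$, it follows that $v$ is regular on $S'$. Local flows lift to the functorial resolution $S$ of $S'$, so $v$ is regular on $S$ as well.

Now $p_E=0$ for every divisor $E$ of $S$, so the $\eta_i$ have no horizontal poles on $S$. Hence the general fiber $S_b$ is of general type, and has finitely many automorphisms. The flow gives a local holomorphic section of $\operatorname{Isom}_B(S_b\times B,S)$. This scheme is locally of finite type and has finite fibers, so the section is algebraic. \qed

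\medskip
{\it Proof of Theorem \ref{thm:iff}.}
If the system has no natural boundary and is not of general type, it has the Painlev\'e property by Lemma \ref{lem:forms}.

Conversely, assume the Painlev\'e property. Then all singular points lie in $\Sigma$, so there is no natural boundary. If the system were of general type, its general solution would be algebraic by Proposition \ref{prop:conv}. There would then be a nonconstant $g\in K$ with $vg=0$. The subfield $\C(t,g)$ contradicts primitivity, as $N\ge3$. \qed

\section{Painlev\'e Equations}\label{sec:OP}

We use the terminology of \cite{STT}. Let $(S,Y)$ be a generalized rational Okamoto--Painlev\'e pair of additive type such that $D=Y_{red}=\sum Y_i$ has normal crossings. Thus $Y\in|-K_S|$, we have $Y\cdot Y_i=0$ for all $i$, and $D$ is a tree of smooth rational curves. The pair is non-fibered exactly when $\cO(S-D)=\C$ \cite[Proposition 1.3]{STT}.

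\begin{Proposition}\label{prop:liou}
If $(S,Y)$ is non-fibered, every psh function of logarithmic growth on $S-D$ is constant.
\end{Proposition}

{\it Proof.}
Otherwise there is a nonconstant one with $w\ge0$. On $S$ write $dd^cw=T-\sum a_i[Y_i]$, where $T\ge0$ has no mass on $D$. The $a_i\ge0$ are not all zero. For $x\in Y_i$ the Lelong number satisfies $0\le\nu(T,x)\le T\cdot Y_i$, as one sees by blowing up $x$. Since $T\cdot Y=0$, all these numbers vanish. So $\sum a_iY_i$ is proportional to $Y$, and after scaling it equals $Y$. Thus $w$ defines a positively curved metric $h$ on $\cO(Y)$, with no Lelong numbers, for which the canonical section is bounded.

For $c\geq0$ put $L_c=\lceil cY\rceil$. Give $L_c$ the product of $h^c$ and the metric defined by the divisor $L_c-cY$. Its multiplier ideal is trivial. For $c>0$ the injectivity theorem of Gongyo and Matsumura \cite[Theorem 1.3]{GM} shows that
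\[
H^1(K_S+L_c)\longrightarrow H^1(K_S+L_{c+1})
\]
is injective. The same then holds for the map to $H^1(K_S+L_{c'})$ whenever $c<c'\le c+1$.

Let $0=c_0<\dots<c_r=1$ be a subdivision so fine that each $E_j=L_{c_j}-L_{c_{j-1}}$ is reduced. Since $H^0(K_S+L_0)=0$ and $H^0(K_S+L_1)=\C$, some $(K_S+L_{c_j})|_{E_j}$ has a nonzero section. The bundle $\cO(Y)|_D$ is trivial, because $D$ is a tree of rational curves. So $(K_S+L_{c_j+1})|_{E_j}$ also has a nonzero section, and this one lifts to $S$ by injectivity. Hence $h^0(Y)=h^0(K_S+L_2)>h^0(K_S+L_1)=1$, which contradicts $\cO(S-D)=\C$. \qed

\begin{Theorem}
Let $(\mathcal S,\mathcal D)\to\mathcal M\times\mathcal B$ be an algebraic family of such pairs over a smooth base, with $\mathcal B$ Zariski open in the $t$-line, and with almost every member non-fibered. Let $\tilde v$ be any regular lift of $\partial/\partial t$ to $\mathcal S-\mathcal D$. Then, for every value of the parameters, every solution continues meromorphically along every path in $\mathcal B$.
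\end{Theorem}

{\it Proof.}
The proof of Lemma \ref{lem:R} (1) applies to $\tilde v$ on $\mathcal S-\mathcal D$. By Proposition \ref{prop:liou}, $u$ is constant on almost every fiber, hence on every fiber. So $R$ is bounded below over compact subsets of $\mathcal M\times\mathcal B$, and we conclude as in Lemma \ref{lem:PP}. \qed

\medskip
This applies to all the equations of \cite[Theorem 6.1]{STT}, including those of types $\tilde D_7$ and $\tilde D_8$. It uses neither their explicit form nor an associated linear equation.

\section{Examples}\label{sec:ex}

\begin{Example}
The system $z'=-z^2$, $y'=-z^2y$ has the general solution $z=1/(t-c)$, $y=c'e^{z}$. Here $\rho=|s+1/z|$, so $F=\C(t,z)$. This shows that primitivity is needed in Theorem \ref{thm:ess}.
\end{Example}

\begin{Example}\label{ex:hilb}
We give a Hilbert modular analogue of Chazy's equation. Let $\Gamma\subset PSL_2(\R)^2$ be a torsion-free irreducible cocompact lattice, and put $S=\Gamma\backslash\bH^2$. Let $M$ be the variety of $2$-jets of parametrized leaves of the foliation by the discs $\bH\times\{w\}$. Each jet comes from a unique M\"obius map $g$, so
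\[
M=\Gamma\backslash\bigl(\{g\in PSL_2(\C):g(0)\in\bH\}\times\bH\bigr).
\]
The flow $g\mapsto g(\cdot+s)$ is generated by a vector field $v_0$. This field is algebraic by GAGA, because it lies in a finite dimensional representation of the structure group of $M\to S$. Put $X=M\times\C$ and $v=v_0+\partial_t$.

Let $\phi$ be a holomorphic function on $M$. For each $g$, the image of $PSL_2(\R)g\times\bH$ in $M$ is compact. It is foliated by dense copies of $\bH$, so $\phi$ is constant on it by the maximum principle. Thus $\phi$ is independent of $w$ and invariant under $PSL_2(\R)$, hence constant. So the fibers of $X$ have no nonconstant functions.

On the other hand, the curve $s\mapsto(g(s),w)$ in the compact surface $S$ has hyperbolic speed $|g'|/\operatorname{Im}g$. This tends to infinity at every point of the boundary of $g^{-1}(\bH)$. Hence every solution has a circle or a line as natural boundary, and the second alternative of Corollary \ref{cor:main} does occur.
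\end{Example}

\end{document}
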